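\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\tv}{\mathrm{TV}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title{Carries, Perfect Shuffles, and the Fastest Way to Riffle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Gilbert--Shannon--Reeds model, $\frac32\log_2 n$ riffle shuffles are
needed to mix $n$ cards. We show that if the riffles are independent but their
laws may be chosen freely, then the best possible number is
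$\log_2 n+O(\log\log n)$. It is attained by one ``unpredictable'' riffle, a few
perfect shuffles, and ordinary shuffles thereafter. With $j$ perfect shuffles
there is a cutoff at $(1+2^{-j-1})\log_2 n$. Merely making the second of a
sequence of ordinary shuffles perfect moves the cutoff to $\frac54\log_2 n$.
The proofs represent descents as carries.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

We use the carries in a column of random numbers to study an extremal question
about cards: what is the smallest number of independent riffle shuffles that can
mix a deck of size $n$? The usual model of shuffling takes $\frac32\log_2 n$. It
turns out that a third of these shuffles can be saved, and no more. The saving
comes from making a few of the early shuffles \textit{less} random. The three
parts of this introduction describe the shuffling problem, recall its link with
carries, and state the results.

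\subsection{Shuffling}\label{sub11}

Number the cards and their positions $0,1,\dots,n-1$ from the top. A shuffle is a
permutation $\pi$, which moves the card in position $i$ to position $\pi(i)$. Let
$d(\pi)$ be its number of descents, that is, of indices with $\pi(i+1)<\pi(i)$. A
\textit{riffle} cuts the deck into two packets and interleaves them, keeping each
packet in order. Thus the riffles are the permutations with $d(\pi)\leq1$.

By a \textit{procedure} of length $t$ we mean a sequence of $t$ independent
random riffles, whose laws may depend on $n$ and on the step. Its
\textit{distance} is the total variation distance between the law of the final
arrangement and the uniform law. An extra independent shuffle, at either end,
cannot increase the distance. Let $T(n,\epsilon)$ be the least length of a
procedure with distance at most $\epsilon$. Independence is what makes this a
question about mixing. Without it one could choose a uniform permutation in
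advance and write it as a product of $\lceil\log_2n\rceil$ riffles.

In a Gilbert--Shannon--Reeds (GSR) shuffle, all $2^n$ ways of cutting and
interleaving are equally likely. Refining work of Aldous \cite{ald}, Bayer and
Diaconis \cite{bd} proved the following.
\begin{itemize}
\item With $a=2^s$, the chance that $s$ GSR shuffles produce $\pi$ is
\begin{equation}\label{bdformula}
P_a(\pi)=\frac1{a^n}\binom{n+a-d(\pi)-1}{n}.
\end{equation}
A permutation with this law is called an $a$-shuffle.
\item If $\xi_0<\dots<\xi_{n-1}$ are $n$ independent uniform points of $[0,1]$ in
increasing order, then the ranks of the fractional parts of
$a\xi_0,\dots,a\xi_{n-1}$ form an $a$-shuffle.
\item Repeated GSR shuffles have a cutoff at $\frac32\log_2n$ with a bounded
window.
\end{itemize}
Here a cutoff at $t_n$ with a bounded window means that for each $\epsilon>0$
there is a $c$ such that, for all large $n$, the distance is above $1-\epsilon$
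before time $t_n-c$ and below $\epsilon$ after time $t_n+c$.

There is also an easy lower bound for all procedures. A riffle splits each
increasing run of a permutation into at most two, so a product of $t$ riffles has
fewer than $2^t$ descents. The number of descents of a uniform permutation has
mean $(n-1)/2$ and variance $(n+1)/12$. By Chebyshev's inequality, for fixed
$0<\epsilon<1$ and large $n$,
\begin{equation}\label{easy}
\log_2n-2\leq T(n,\epsilon)\leq\tfrac32\log_2n+O(1).
\end{equation}

The evidence so far has pointed to the upper end of this range. Biased cuts slow
the mixing \cite{lal,sel}. Sellke, Shi and Wang \cite{ssw} find the cutoff for
general laws of the cut, with uniform interleaving, and show that none is
asymptotically faster than GSR. They single out non-uniform interleavings as the
main remaining challenge. Of these, the Thorp shuffle mixes $2^d$ cards in order
$d$ steps, but needs at least $2d-O(1)$ \cite{thorp}. Markovian interleavings are
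studied in \cite{jm}, and whether some of them improve on GSR is explored in
\cite{pal}. We know of no earlier procedure shown to lower the constant
$\frac32$.

\subsection{Carries}\label{sub12}

Add the digits $7,9,4,8,3,6$ one at a time, recording only the last digit of the
running sum:
\begin{equation*}
\begin{array}{r|cccccc}
\text{digit}&7&9&4&8&3&6\\
\text{running sum mod }10&7&6&0&8&1&7\\
\text{carry}& &\textit{1}&\textit{1}&\textit{0}&\textit{1}&\textit{0}
\end{array}
\end{equation*}
A carry occurs exactly where the running sum has a descent. The same holds for
real numbers added mod $1$. This observation goes back to Stanley \cite{sta} and
is developed in \cite{bdf}.

Diaconis and Fulman \cite{df} matched the carries chain of Holte \cite{holte}
with the number of descents under repeated shuffling, and used this to find how
fast certain features of the deck mix. We use the link to describe the whole
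deck. When $a$ is much larger than $n$, an $a$-shuffle is close to the ranking of
the running sums mod $1$ of independent, slightly biased numbers. The bias is
about $\beta=n/a$. Two cards that start $d$ places apart are separated by $d$
summands, and so keep a dependence of order $\beta^d$. Since there are $n$
adjacent pairs, mixing requires $n\beta^2$ to be small. This is the source of the
constant $\frac32$.

\subsection{The speedup}\label{sub13}

A \textit{perfect shuffle} cuts off the top $\lceil n/2\rceil$ cards and
interleaves the packets alternately, leaving the top card on top; see \cite{dgk}.
Two perfect shuffles put $11$ cards in the order
\[
0\ \ 3\ \ 6\ \ 9\ \ 1\ \ 4\ \ 7\ \ 10\ \ 2\ \ 5\ \ 8 .
\]
After $j$ perfect shuffles, almost all former neighbors are $2^j$ places apart.
This alone achieves nothing, because the new neighbors are known. The remedy is
to precede the perfect shuffles by one random riffle whose interleaving is hard
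to predict on every scale. Such an \textit{unpredictable riffle} is defined in
Section \ref{sec3}. Let $\cP_j$ denote the procedure consisting of one
unpredictable riffle, then $j$ perfect shuffles, then GSR shuffles. Our main
result is that the lower end of \eqref{easy} is the truth.

\begin{theorem}\label{main}
Let $j=\lceil\log_2\log_2n\rceil$. After
$\lceil\log_2n+6\log_2\log_2n\rceil$ riffles in all, the procedure $\cP_j$ has
distance $O(1/\log n)$. Consequently, for every fixed $0<\epsilon<1$,
\[
T(n,\epsilon)=\log_2n+O(\log\log n).
\]
\end{theorem}

For fixed $j$, each further perfect shuffle halves the excess over $\log_2n$.

\begin{theorem}\label{halving}
For every fixed $j\geq0$, the procedure $\cP_j$ has a cutoff at
$(1+2^{-j-1})\log_2n$ with a bounded window.
\end{theorem}

Section \ref{sec2} sets up the representation by carries, and Section \ref{sec3}
proves the upper bounds. Section \ref{sec4} proves the lower bounds. It shows
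that $r$ arbitrary riffles followed by GSR shuffles can never beat
$(1+2^{-r-1})\log_2n$, so that Theorem \ref{halving} wastes at most one special
riffle. It also shows that the term $\log\log n$ in Theorem \ref{main} has the
right order among procedures ending in $\log_2n$ GSR shuffles.

Section \ref{sec5} treats the simplest procedure of this kind, in which the
second shuffle is perfect and all the others are GSR. It has a cutoff at
$\frac54\log_2n$. It follows that a dealer who makes a perfect shuffle with
probability $1/\log_2n$ at each step has no cutoff at all.

Chatterjee and Diaconis \cite{cd} speed up general Markov chains by inserting
deterministic jumps, typically generic permutations. Such jumps are not available
here, since a generic rearrangement of the deck itself costs about $\log_2n$
riffles. Shelf shuffles have a cutoff with the constant $\frac54$ \cite{co}, but
they reverse packets and so are not riffles. The idea of hiding a weak signal
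along an unpredictable path is taken from Arias-Castro, Cand\`es, Helgason and
Zeitouni \cite{achz}. The paths themselves come from percolation theory
\cite{bpp,hm}.

\section{Shuffling as Addition}\label{sec2}

This section replaces the final run of GSR shuffles by a random walk on the
circle, and then expands the density of the walk into orthogonal pieces. Below,
$C$ denotes an absolute constant that may change from line to line, and
\[
\theta=n/a.
\]

Given $\beta>0$, let $K(u)=\beta e^{-\beta u}/(1-e^{-\beta})$ for $0\leq u<1$,
regarded as a probability density on $\mathbb{R}/\mathbb{Z}$. Let $X_0$ be
uniform, and let $X_i=X_{i-1}+E_i \bmod 1$, where the $E_i$ are independent with
density $K$. Then $X=(X_0,\dots,X_{n-1})$ has density
\[
q(x)=\prod_{i=1}^{n-1}K(x_i-x_{i-1})
\]
on $[0,1)^n$. Put $\kappa=K-1$. The supremum and infimum of $K$ differ by $\beta$,
and $K$ has average $1$. Thus
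\begin{equation}\label{kappa}
\int_0^1\kappa=0,\qquad|\kappa|\leq\beta.
\end{equation}
Write $\operatorname{rk}(x)$ for the permutation that sends $i$ to the rank of
$x_i$. Let $p(x)=n!\,P_a(\operatorname{rk}(x))$. This is the density that depends
only on the ranks and makes them an $a$-shuffle.

\begin{prop}\label{carry}
If $a\geq3n$, there is a $\beta$ with $\frac34\theta\leq\beta\leq\frac32\theta$
for which $\|p-q\|_{\tv}\leq4\theta$.
\end{prop}

\begin{proof}
Let $d=d(x)$ be the number of descents of $x$. By \eqref{bdformula}, $p$ is
proportional to $e^{-\psi(d)}$, where $\psi(y)=-\sum_{i=0}^{n-1}\log(a-y+i)$. For
$0\leq y\leq n-1$,
\[
\frac n{a+n}\leq\psi'(y)\leq\frac n{a-n},\qquad
0\leq\psi''(y)\leq\frac n{(a-n)^2}.
\]
Let $\bar d$ be the mean of $d$ under $p$, and take $\beta=\psi'(\bar d)$. This
lies in the stated range. By Taylor's theorem,
$R=\psi(d)-\psi(\bar d)-\beta(d-\bar d)$ satisfies
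\[
0\leq R\leq\lambda\frac{(d-\bar d)^2}n,\qquad
\lambda=\frac{n^2}{2(a-n)^2}\leq\frac18.
\]

Generate the $a$-shuffle from $n$ independent uniform points as in Section
\ref{sub11}. Moving one point deletes one term from the sequence of fractional
parts and inserts another. A deletion removes $0$ or $1$ descents and an insertion
adds $0$ or $1$, so $d$ changes by at most $1$. The bounded differences inequality
\cite{mcd} gives $\PP((d-\bar d)^2/n>v)\leq2e^{-2v}$. Hence
\[
\EE_pe^R\leq1+\int_0^\infty2\lambda e^{(\lambda-2)v}\,dv\leq1+2\lambda.
\]
The density $q_0$ proportional to $e^{-\beta d}$ equals $pe^R/\EE_pe^R$, which is
at least $p/(1+2\lambda)$. Thus $\|p-q_0\|_{\tv}\leq2\lambda\leq\theta$.

Finally, each descent is a carry, so the fractional parts of the increments
$x_i-x_{i-1}$ add up to $x_{n-1}-x_0+d$. Therefore $q$ is proportional to
$q_0e^{-\beta(x_{n-1}-x_0)}$. This gives $q\geq e^{-2\beta}q_0$, and so
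$\|q-q_0\|_{\tv}\leq2\beta\leq3\theta$.
\end{proof}

From now on $\beta$ has the value given by Proposition \ref{carry}. For a random
permutation $\pi$, let $\Delta(\pi,a)$ be the distance to uniform of $\pi$
followed by an independent $a$-shuffle. With $\pi$ independent of $X$, set
$Y_i=X_{\pi(i)}$. The vector $Y$ has density
\[
f(y)=\EE\,q(y\circ\pi^{-1}).
\]

\begin{cor}\label{reduce}
If $a\geq3n$, then $\bigl|\Delta(\pi,a)-\|f-1\|_{\tv}\bigr|\leq4\theta$. In
particular, $\Delta(\pi,a)\leq4\theta+\|f-1\|_2$.
\end{cor}

\begin{proof}
Suppose that $X$ had density $p$ instead of $q$. Then
$\operatorname{rk}(Y)=\operatorname{rk}(X)\circ\pi$ would be $\pi$ followed by an
$a$-shuffle, and the density of $Y$ would depend only on its ranks. The distance
of $Y$ from Lebesgue measure would thus be exactly $\Delta(\pi,a)$. Now apply
Proposition \ref{carry}.
\end{proof}

Recall the Hoeffding decomposition \cite{hoe}. For $S\subseteq\{0,\dots,n-1\}$,
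let $H_S$ consist of the functions in $L^2([0,1)^n)$ that depend only on the
coordinates in $S$ and integrate to zero in each of them. Then $L^2$ is the
orthogonal sum of the $H_S$. To project onto $H_S$, one integrates out the
coordinates outside $S$ and then centers in each coordinate of $S$.

Call a set $A$ of at least two positions a \textit{cluster}, and let
$\spn A=\max A-\min A$. A \textit{configuration} $\cC$ is a family, possibly
empty, of clusters whose intervals $[\min A,\max A]$ are disjoint. Write $V(\cC)$
for the union of its clusters, and put
\[
w(\cC)=\prod_{A\in\cC}\beta^{\spn A}.
\]
A given set $V$ is the union of at most $2^{|V|}$ configurations.

\begin{lemma}\label{expand}
One can write $q=1+\sum_{\cC\neq\emptyset}q_\cC$, where $q_\cC\in H_{V(\cC)}$ and
$\|q_\cC\|_2\leq w(\cC)$.
\end{lemma}

\begin{proof}
By \eqref{kappa}, the convolution powers of $K$ are $K^{*d}=1+\kappa^{*d}$, with
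$|\kappa^{*d}|\leq\beta^d$. For $V=\{\tau_1<\dots<\tau_k\}$, integrating out the
other coordinates of $q$ leaves
\[
\prod_{i=2}^{k}\left(1+\kappa^{*(\tau_i-\tau_{i-1})}
(x_{\tau_i}-x_{\tau_{i-1}})\right).
\]
Multiply this out. Each term links some consecutive elements of $V$, and so
divides $V$ into blocks. If a block has just one element, the term does not depend
on that coordinate, and its projection onto $H_V$ vanishes. Otherwise the blocks
form a configuration $\cC$, and the term is bounded by $w(\cC)$. Let $q_\cC$ be its
projection onto $H_V$.
\end{proof}

\section{Upper Bounds}\label{sec3}

This section defines the unpredictable riffle and bounds the distance of $\cP_j$
for all $j$ at once. Proposition \ref{hide} holds for any first stage $\pi$. It
reduces the problem to showing that the cards in nearby positions are hard to
guess. Lemma \ref{unpred} supplies the estimate needed for this.

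Let $J=\lfloor\log_2n\rfloor+1$. To each dyadic interval $I=[i2^l,(i+1)2^l)$ with
$0\leq l<J$, attach an independent uniform variable $\omega_I\in[0,1]$. For
$0\leq h\leq n$, put
\[
\alpha_h=\frac15+\frac1{5J}\sum_{I\ni h}\omega_I,\qquad
N(h)=\lfloor\alpha_0+\dots+\alpha_{h-1}\rfloor.
\]
Since $\frac15\leq\alpha_h\leq\frac25$, the increments of $N$ are $0$ or $1$. The
\textit{unpredictable riffle} $\rho$ cuts off the top $N(n)$ cards. It fills
position $h$ from the top packet if $N(h+1)>N(h)$, and from the bottom packet
otherwise. The walk $N$ is a version of the construction of H\"aggstr\"om and
Mossel \cite{hm}, with equal weights on all scales. Let $\varphi$ denote the
perfect shuffle.

\begin{theorem}\label{upper}
For all $n\geq2$, $j\geq0$ and $a\geq1$, with $L=2^j$,
\[
\Delta(\varphi^j\circ\rho,a)\leq C\sqrt n\,(4\theta)^L
+CL^{3/2}(\log n)^{5/2}\theta.
\]
\end{theorem}

The first term comes from cards that are at least $L$ places apart when the GSR
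shuffles begin, and the second from cards that are closer. Accordingly, call a
cluster \textit{long} if its span is at least $L$, and \textit{short} otherwise.
For a random permutation $\pi$ and a set $V$ of positions, let
\[
m(V)=\max_S\PP(\pi^{-1}(V)=S).
\]
This is the best chance of guessing which set of cards $\pi$ puts in $V$.

\begin{prop}\label{hide}
Suppose that $\beta\leq\frac1{10}$, and let $\Lambda=4n(5\beta^2)^L$. For any
random permutation $\pi$,
\[
\|f-1\|_2\leq\sqrt{e^\Lambda-1}+e^{\Lambda/2}\sum_{\cS}
w(\cS)\sqrt{2^{|V(\cS)|}\,m(V(\cS))},
\]
where $\cS$ runs over the nonempty configurations of short clusters.
\end{prop}

\begin{proof}
Split each configuration into its short part $\cS$ and its long part $\cL$. By
Lemma \ref{expand}, $f-1=\sum_\cS G_\cS$, where $\cS$ may now be empty and
\[
G_\cS(y)=\sum_\cL\EE\,q_{\cS\cup\cL}(y\circ\pi^{-1}).
\]
Here $\cL$ runs over the configurations of long clusters for which $\cS\cup\cL$ is
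a nonempty configuration.

Fix $\cS$, write $V=V(\cS)$, and set
$p(\cL,S)=\PP(\pi^{-1}(V\cup V(\cL))=S)$. On the event in this definition,
$q_{\cS\cup\cL}(y\circ\pi^{-1})$ lies in $H_S$. So the component of $G_\cS$ in
$H_S$ has norm at most $w(\cS)\sum_\cL p(\cL,S)w(\cL)$. Only those $\cL$ for which
$V(\cL)$ has $l=|S|-|V|$ elements contribute. Given $\pi$, the event determines
$V(\cL)$, which leaves at most $2^l$ choices of $\cL$. Thus
\[
\sum_\cL p(\cL,S)\leq2^l\,\PP(\pi^{-1}(V)\subseteq S)
\leq2^l2^{|S|}m(V)=4^l2^{|V|}m(V).
\]
By the Cauchy--Schwarz inequality, the squared norm of the component is at most
\[
w(\cS)^22^{|V|}m(V)\sum_\cL p(\cL,S)\,4^{|V(\cL)|}w(\cL)^2.
\]
Summing over $S$, and using orthogonality and $\sum_Sp(\cL,S)=1$, gives
\[
\|G_\cS\|_2^2\leq w(\cS)^22^{|V|}m(V)\sum_\cL4^{|V(\cL)|}w(\cL)^2.
\]

A cluster is specified by its first element, its span, and a subset of the
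positions in between. Hence
\[
\sum_{A\text{ long}}4^{|A|}\beta^{2\spn A}
\leq n\sum_{s\geq L}16\cdot5^{s-1}\beta^{2s}\leq\Lambda.
\]
The sum over $\cL$ is therefore at most $e^\Lambda$. When $\cS$ is empty, the
empty $\cL$ is excluded and the sum is at most $e^\Lambda-1$. The triangle
inequality over $\cS$ finishes the proof.
\end{proof}

The next lemma is the only property of $\rho$ used in Theorem \ref{upper}. For a
GSR shuffle, the factors $1/g_i$ would be replaced by $1/\sqrt{g_i}$.

\begin{lemma}\label{unpred}
Let $0\leq h_1<\dots<h_k<n$. Put $h_0=0$, $h_{k+1}=n$ and $g_i=h_i-h_{i-1}$. For
any set $S$ of cards,
\[
\PP\left(\rho^{-1}\{h_1,\dots,h_k\}=S\right)
\leq2^kn\prod_{i=1}^{k+1}\min\left(1,\frac{20J}{g_i}\right),
\]
where the first factor of the product is $1$ if $g_1=0$.
\end{lemma}

\begin{proof}
Specify the cut $N(n)$ and the packet from which each $h_i$ is filled. There are
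at most $2^kn$ choices. The packets stay in order, and the top packet holds the
smaller cards, so $S$ now determines the card in each position $h_i$. The card in
position $h$ is $N(h)$ if it comes from the top packet, and $N(n)+h-N(h)$
otherwise. Hence all of $N(h_1),\dots,N(h_{k+1})$ are prescribed.

Each nonempty interval $[h_{i-1},h_i)$ contains a dyadic interval $I_i$ of length
at least $g_i/4$. Condition on all the $\omega_I$ except the $\omega_{I_i}$, and
then reveal these from left to right. The sum $\alpha_0+\dots+\alpha_{h_i-1}$ does
not involve the variables revealed after $\omega_{I_i}$, and it involves
$\omega_{I_i}$ with coefficient $|I_i|/(5J)$. So its integer part takes the
prescribed value with conditional probability at most $5J/|I_i|\leq20J/g_i$.
\end{proof}

We also need a formula for repeated perfect shuffles. Let
$n'=2\lceil n/2\rceil-1$, so that $n-1\leq n'\leq n$. Then $\varphi(h)=2h$ on the
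top packet and $\varphi(h)=2h-n'$ on the bottom packet. By induction on $j$,
\begin{equation}\label{faro}
\varphi^j(h)=Lh-b(h)n',
\end{equation}
where $b(h)$ is nondecreasing in $h$ and takes values in $\{0,\dots,L-1\}$.

\begin{proof}[Proof of Theorem \ref{upper}]
Put $B=40JL$. The theorem is trivial unless both terms on its right side are less
than $1$. Taking $C$ large, we may therefore assume that $a\geq3n$,
$\beta\leq\frac1{10}$, $\Lambda\leq1$ and $60BJ\beta\leq\frac12$. We apply
Proposition \ref{hide} to $\pi=\varphi^j\circ\rho$.

Let $\cS$ consist of short clusters $A_1,\dots,A_k$, listed from the top, and let
$V=V(\cS)$. Define the gaps
\[
\gamma_1=\min A_1+1,\qquad\gamma_i=\min A_i-\max A_{i-1}\ \ (2\leq i\leq k),
\qquad\gamma_{k+1}=n-\max A_k.
\]
We compare these with the gaps of the set $H=\varphi^{-j}(V)$. Let $\tau\in A_i$
and $h=\varphi^{-j}(\tau)$. Let $g$ be the distance from $h$ to the preceding
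element of $H$, or $g=h$ if there is none. We claim that
\begin{equation}\label{gap}
Lg\geq\gamma_i-1.
\end{equation}
Note that $\tau\geq\gamma_i-1$. If there is no preceding element, then
$Lg\geq\tau$ by \eqref{faro}. Otherwise let $h'$ be that element and let
$\tau'=\varphi^j(h')$. Then
\[
Lg=\tau-\tau'+(b(h)-b(h'))n'.
\]
If $b(h)>b(h')$, this is at least $\tau$, because $\tau'\leq n'$. If
$b(h)=b(h')$, then $\tau-\tau'=Lg\geq L$. Since $A_i$ is short, $\tau'$ lies in an
earlier cluster, and $Lg\geq\gamma_i$. This proves \eqref{gap}. At the bottom of
the deck, \eqref{faro} gives similarly
$L(n-\max H)\geq n-\max A_k=\gamma_{k+1}$.

By \eqref{gap}, each element of $A_i$ contributes a factor of at most
$\min(1,B/\gamma_i)$ in Lemma \ref{unpred}. Every cluster has at least two
elements, so
\[
m(V)\leq2^{|V|}\,\frac{nB}{\gamma_{k+1}}\prod_{i=1}^k\frac{B^2}{\gamma_i^2}.
\]
Let $\sigma$ be the sum of the spans and let
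$G=\gamma_1+\dots+\gamma_{k+1}=n+1-\sigma$. Then $G\leq n\leq2^\sigma G$. The
term of $\cS$ in Proposition \ref{hide} is thus at most
\begin{equation}\label{term}
B^{k+1/2}\prod_{i=1}^k2^{|A_i|}(\sqrt2\beta)^{\spn A_i}
\cdot\sqrt{\frac G{\gamma_{k+1}}}\ \prod_{i=1}^k\frac1{\gamma_i}.
\end{equation}

Fix the shapes of the clusters, and hence $G$, and sum over the gaps. The largest
gap is at least $G/(k+1)$, and it is determined by the others. Also
$\sum_{g\leq n}1/g\leq J$ and $\sum_{g\leq G}\sqrt{G/g}\leq2G$. Separating the case
in which $\gamma_{k+1}$ is largest from the other $k$ cases, we get
\[
\sum_{\gamma_1+\dots+\gamma_{k+1}=G}\sqrt{\frac G{\gamma_{k+1}}}\
\prod_{i=1}^k\frac1{\gamma_i}
\leq\sqrt{k+1}\,J^k+2k(k+1)J^{k-1}\leq(6J)^k.
\]
Summing over the shape of each cluster gives a factor of at most
\[
\sum_{s\geq1}4\cdot3^{s-1}(\sqrt2\beta)^s\leq10\beta.
\]
Hence the sum of \eqref{term} over all $\cS$ is at most
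\[
B^{1/2}\sum_{k\geq1}(60BJ\beta)^k\leq120B^{3/2}J\beta
\leq CL^{3/2}(\log n)^{5/2}\theta.
\]
Since $\Lambda\leq4n(4\theta)^{2L}$, the theorem follows from Proposition
\ref{hide} and Corollary \ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\log_2n\leq L\leq2\log_2n$. The number of GSR shuffles is at least
$\log_2n+5\log_2\log_2n-2$, so $\theta\leq4(\log_2n)^{-5}$. For large $n$, the
first term in Theorem \ref{upper} is at most $C\sqrt n\,2^{-L}\leq C/\sqrt n$. The
second is $O(1/\log n)$. The statement about $T(n,\epsilon)$ follows from this and
\eqref{easy}.
\end{proof}

\section{Lower Bounds}\label{sec4}

This section shows that the first term in Theorem \ref{upper} is a real
obstruction. The test statistics are
\[
Z_m=\sum_{i=0}^{n-2}\exp\bigl(-2\pi\mathrm{i}\,m(Y_{i+1}-Y_i)\bigr),
\qquad m\geq1.
\]
In exponents and in $z_m$ below, $\pi$ is the usual constant. A pair of
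consecutive cards that the first stage places $d$ positions apart, in the correct
order, contributes $z_m^d$ to the mean of $Z_m$, where
\[
z_m=\int_0^1K(u)e^{-2\pi\mathrm{i}mu}\,du=\frac\beta{\beta+2\pi\mathrm{i}m}.
\]
A cleverly chosen first stage might make these contributions cancel. The following
lemma shows that it cannot do so at all frequencies. For an integer $L\geq1$, put
\[
\mu=(2^{-18L}\beta)^L.
\]

\begin{lemma}\label{nocancel}
Let $\beta\leq\frac12$. Let $\nu_1,\dots,\nu_n\in[0,1]$ satisfy
$\sum_{d\leq L}\nu_d\geq1/(10L)$. Then $|\sum_d\nu_dz_m^d|\geq\mu$ for some
$m\in\{6,6^2,\dots,6^{4L}\}$.
\end{lemma}

\begin{proof}
Let $u_l=|z_{6^l}|$. Then $u_0\leq\frac1{12}$, $u_l\geq\beta/(7\cdot6^l)$ and
$u_{l+1}\leq u_l/5$. Let $d_l$ be an index that maximizes $\nu_du_l^d$. Since
$u_l$ decreases, $d_l$ is nonincreasing in $l$. Some $d\leq L$ has
$\nu_d\geq1/(10L^2)$, so
\begin{equation}\label{top}
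\nu_{d_l}u_l^{d_l}\geq\frac{u_l^L}{10L^2}.
\end{equation}
Taking $l=0$ and using $10L^2\leq12^L$ gives $d_0\leq2L$. The sequence
$d_0,\dots,d_{4L}$ thus has fewer than $2L$ strict decreases. So
$d_{l-1}=d_l=d_{l+1}$ for some $1\leq l<4L$.

Maximality at $l-1$ for $d>d_l$, and at $l+1$ for $d<d_l$, gives
\[
\nu_du_l^d\leq5^{-|d-d_l|}\,\nu_{d_l}u_l^{d_l}.
\]
The other terms therefore add up to at most half of the largest one. By
\eqref{top}, with $m=6^l$,
\[
\Bigl|\sum_d\nu_dz_m^d\Bigr|\geq\frac1{20L^2}
\left(\frac\beta{7\cdot6^{4L}}\right)^L\geq\mu.\qedhere
\]
\end{proof}

\begin{prop}\label{detect}
Let $1\leq L\leq M$ be integers and let $a\geq3n$. Suppose that the random
permutation $\pi$ always has fewer than $M$ descents. Suppose also that, with
probability at least $1-\epsilon$, at least $n/(10L)$ indices $i$ satisfy
$1\leq\pi(i+1)-\pi(i)\leq L$. Then
\[
\Delta(\pi,a)\geq1-\epsilon-4\theta-\frac{80M}{n\mu^2}.
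\]
\end{prop}

\begin{proof}
We may assume that $n\mu\geq4M$, since otherwise the bound is negative. Let $F$ be
the event that $|Z_m|>n\mu/4$ for some $m\in\{6,\dots,6^{4L}\}$. Under Lebesgue
measure the terms of $Z_m$ are orthonormal, so $F$ has probability at most
$64L/(n\mu^2)$.

Now let $Y_i=X_{\pi(i)}$, and condition on a value of $\pi$ that has the required
number of indices. Let $n\nu_d$ be the number of $i$ with $\pi(i+1)-\pi(i)=d$, and
take $m$ from Lemma \ref{nocancel}. The descents of $\pi$ contribute less than $M$
to the mean of $Z_m$ in absolute value. Thus $|\EE Z_m|\geq n\mu-M\geq3n\mu/4$.

The $i$th term of $Z_m$ is a function of the increments $E_\tau$ with $\tau$ in an
interval, namely those between positions $\pi(i)$ and $\pi(i+1)$. Terms with
disjoint intervals are independent. Each increment lies in at most $2M$ of the
intervals: at most one for each increasing run of $\pi$, and one for each descent.
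If two intervals meet, the first increment of one lies in the other. So at most
$4Mn$ ordered pairs of terms are correlated, and $\operatorname{Var}Z_m\leq4Mn$. By
Chebyshev's inequality, $F$ fails with conditional probability at most
$16M/(n\mu^2)$. The result follows from Corollary \ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{halving}]
Let $L=2^j$, and let the number of GSR shuffles be $(1+\frac1{2L})\log_2n+c$. Then
$\theta=2^{-c}n^{-1/(2L)}$. By Theorem \ref{upper}, the distance is at most
$C(4\cdot2^{-c})^L+o(1)$, which is small for large $c$.

For the lower bound, note that $\rho$ has at most $2n/5$ cards in its top packet.
These divide the bottom packet into at most $2n/5+1$ blocks. Hence
$\rho(i+1)=\rho(i)+1$ for at least $n/5-1$ indices $i$. By \eqref{faro}, all but at
most $L-1$ of them satisfy $\pi(i+1)-\pi(i)=L$, where $\pi=\varphi^j\circ\rho$. For
large $n$, Proposition \ref{detect} applies with $M=2L$ and $\epsilon=0$. It shows
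that the distance is at least $1-C_j2^{2Lc}-o(1)$, with $C_j$ depending only on
$j$. This is close to $1$ when $c$ is large and negative.
\end{proof}

The same argument applies to any choice of the first few riffles.

\begin{theorem}\label{lower}
Let $L=2^r$ and $c\geq1$. Suppose that $r$ arbitrary random riffles are followed
by $s$ GSR shuffles, where
\[
s\leq\left(1+\frac1{2L}\right)\log_2n-18L-c.
\]
Then the distance is at least $1-150\cdot4^{-c}-2^{18L+c+3}n^{-1/(2L)}$.
\end{theorem}

\begin{proof}
We may take $s$ as large as allowed, so that $\theta$ lies between
$2^{18L+c}n^{-1/(2L)}$ and twice this number. We may also assume that the stated
bound is positive. Then $a\geq3n$ and $n\geq4L^2$.

The product $\pi$ of the first $r$ riffles has at most $L$ increasing runs. So at
least $n-L$ of the differences $\pi(i+1)-\pi(i)$ are positive, and these add up to
at most $Ln$. At most $Ln/(L+1)$ of them exceed $L$. The number lying in $[1,L]$ is
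therefore at least $n/(L+1)-L\geq n/(4L)$. Apply Proposition \ref{detect} with
$M=L$ and $\epsilon=0$. Since $\beta\geq\frac34\theta$,
\[
n\mu^2\geq\left(\tfrac34\,2^c\right)^{2L}\geq\left(\tfrac94\right)^L4^{c-1},
\]
and so $80L/(n\mu^2)\leq150\cdot4^{-c}$.
\end{proof}

\begin{cor}\label{loglog}
Fix $0<\epsilon<1$. For large $n$, a procedure with distance at most $\epsilon$
whose last $\lceil\log_2n\rceil$ riffles are GSR has length at least
$\log_2n+\frac12\log_2\log_2n-4$.
\end{cor}

\begin{proof}
Otherwise the number $r$ of earlier riffles satisfies
$2^r\leq\frac1{10}\sqrt{\log_2n}$. Theorem \ref{lower}, with $c=\sqrt{\log_2n}$ and
$s=\lceil\log_2n\rceil$, then shows that the distance is $1-o(1)$.
\end{proof}

\section{Two Further Topics}\label{sec5}

For the first step of the speedup, an ordinary shuffle is already unpredictable
enough. This has a consequence for shuffles that are identically distributed.

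\subsection{A single perfect shuffle}\label{sub51}

The estimate behind Proposition \ref{hide} is too wasteful when the first riffle
is GSR. We compare two independent copies of the first stage instead, as is done
for biased cuts in \cite{sel}.

\begin{theorem}\label{one}
The procedure whose second shuffle is perfect and whose other shuffles are GSR has
a cutoff at $\frac54\log_2n$ with a bounded window.
\end{theorem}

\begin{proof}
In this proof $\rho$ is a GSR shuffle and $\pi=\varphi\circ\rho$. Let $N(h)$ be the
number of positions before $h$ that $\rho$ fills from the top packet. The
increments of $N$ are independent fair bits. Let the number of later GSR shuffles
be $\frac54\log_2n+c$. Then $\theta=2^{-c}n^{-1/4}$, and $\eta=\beta^2\sqrt n$ is
within a constant factor of $4^{-c}$.

The number of $i$ with $\rho(i+1)=\rho(i)+1$ is at least the number of $h$ for
which positions $h$ and $h+1$ are filled from the same packet. This is
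Binomial$(n-1,\frac12)$. All but at most one of these $i$ have
$\pi(i+1)-\pi(i)=2$. Proposition \ref{detect}, with $L=2$ and $M=4$, shows that the
distance is at least $1-C\eta^{-2}-o(1)$. This gives the lower bound.

For the upper bound, suppose that $\eta$ is less than a small absolute constant.
Let $D=\eta^{-1/5}$, and condition $\rho$ on the event $|N(n)-n/2|\leq D\sqrt n$.
By Chebyshev's inequality, this changes the distance by at most $1/(4D^2)$. Let
$\pi'$ be an independent copy of the conditioned $\pi$. Let $\Gamma$ be the path on
the cards that joins those which $\pi$ puts in adjacent positions, and define
$\Gamma'$ likewise. Then
\[
\|f\|_2^2=\EE\int\prod_{e\in\Gamma}(1+\kappa_e)\prod_{e\in\Gamma'}(1+\kappa_e)\,dy,
\]
where $\kappa_e$ is $\kappa$ evaluated at the increment of $y$ along the edge $e$.

Expand the integrand over subgraphs of the multigraph formed by the edges of both
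paths. By \eqref{kappa}, a subgraph with a vertex of degree one contributes zero,
and any other subgraph with $l$ edges contributes at most $\beta^l$. The integral
is thus at most $\exp(\sum_l n_l\beta^l)$. Here $n_l$ counts the connected
subgraphs with $l$ edges and no vertex of degree one.

Each such subgraph is traced by a closed walk of length $2l$, and all degrees are
at most $4$. So $n_l\leq16^ln$, and the terms with $l\geq4$ add up to at most
$Cn\beta^4=C\eta^2$. The remaining subgraphs are double edges and triangles. Each
is determined by an edge of one path whose ends are within distance two in the
other path. Let $W$ be the number of edges of $\Gamma$ whose ends are within
distance two in $\Gamma'$. By symmetry and the Cauchy--Schwarz inequality,
\begin{equation}\label{second}
\|f\|_2^2\leq e^{C\eta^2}\,\EE e^{2\beta^2W}.
\end{equation}

Fix $\pi'$ and let $h_0=\lceil n/2\rceil$. Consider the deck just after $\rho$. The
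perfect shuffle places the card in each position $h\geq h_0$ next to the cards from
at most two fixed positions less than $h_0$, and all edges of $\Gamma$ arise in
this way. Call $h$ \textit{bad} if one of its edges is counted by $W$. If $W_0$ is
the number of bad positions, then $W\leq2W_0$.

The path $N(0),\dots,N(h_0)$ and the cut $N(n)$ determine the cards in all
positions less than $h_0$. Given these data, $h$ can be bad only if it holds one of
at most eight known cards, and each such card determines $N(h)$. A
Binomial$(g,\frac12)$ variable takes any given value with probability at most
$(g+1)^{-1/2}$. So for $h_0\leq h_1<\dots<h_k<h_{k+1}=n$ and any $v$, the
unconditioned law of $\rho$ satisfies
\[
\PP(h_1,\dots,h_k\text{ are bad and }N(n)=v)
\leq8^k\prod_{i=1}^{k+1}(h_i-h_{i-1}+1)^{-1/2}.
\]
The smallest factor in the product is at most $\sqrt{2(k+1)/n}$. Each of the others
sums to at most $2\sqrt n$. There are at most $3D\sqrt n$ allowed values of $v$,
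and the conditioning event has probability at least $\frac34$. Under the
conditioned law, therefore,
\[
\EE\binom{W_0}k\leq4\sqrt2\,D\,(k+1)^{3/2}(16\sqrt n)^k\leq6D(48\sqrt n)^k.
\]
It follows that
\[
\EE e^{4\beta^2W_0}=\sum_{k\geq0}(e^{4\beta^2}-1)^k\,\EE\binom{W_0}k\leq1+CD\eta.
\]
By \eqref{second}, $\|f-1\|_2^2\leq CD\eta$. Corollary \ref{reduce} now bounds the
distance by
\[
\frac1{4D^2}+4\theta+C\sqrt{D\eta}\leq C\eta^{2/5}+4\theta,
\]
which is small when $c$ is large.
\end{proof}

\subsection{Identically distributed riffles}\label{sub52}

It is shown in \cite{ssw} that the cutoff survives, at the same place, when a
vanishing fraction of the cuts are erroneous. Occasional changes to the
interleaving behave differently.

\begin{cor}\label{nocutoff}
Suppose that each shuffle, independently, is perfect with probability $1/\log_2n$
and is GSR otherwise. For $\frac54<x<\frac32$, the distance $\Delta_n$ after
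$\lfloor x\log_2n\rfloor$ shuffles satisfies
\[
e^{-x}\leq\liminf_{n\to\infty}\Delta_n\leq\limsup_{n\to\infty}\Delta_n
\leq1-e^{-5/4}+e^{-x}.
\]
In particular, this random walk on the symmetric group has no cutoff.
\end{cor}

\begin{proof}
With probability $e^{-x}+o(1)$, no shuffle is perfect. Since $x<\frac32$, the deck
then lies with probability $1-o(1)$ in a set of uniform measure $o(1)$ \cite{bd}.
This gives the lower bound.

With probability $e^{-5/4}-e^{-x}+o(1)$, there is a last perfect shuffle, it comes
just after a GSR shuffle, and at least $\frac54\log_2n+\sqrt{\log n}$ shuffles
follow it. Given the types of all the shuffles, the distance on this event is
$o(1)$ by Theorem \ref{one}. This gives the upper bound.
\end{proof}

\begin{rem}
At the times in Corollary \ref{nocutoff}, GSR shuffles are still at distance
$1-o(1)$. So identically distributed riffles can be strictly closer to uniform. We
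have not been able to decide whether they can reach distance $o(1)$ in
$(\frac32-\delta)\log_2n$ steps. Our method needs an uninterrupted run of at least
$\log_2n$ GSR shuffles. For the same reason it says nothing about cutoff for the
Markovian shuffles of \cite{jm}.
\end{rem}

\begin{rem}
It remains open whether $T(n,\epsilon)=\log_2n+O(1)$. By Corollary \ref{loglog}, a
procedure attaining this could not end in $\lceil\log_2n\rceil$ GSR shuffles. Our
constants have not been optimized, and the theorems make no claim about a deck of
$52$ cards.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ald} D. Aldous, Random walks on finite groups and rapidly mixing Markov
chains, \textit{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986,
Springer, 1983, 243--297.

\bibitem{achz} E. Arias-Castro, E. Cand\`es, H. Helgason and O. Zeitouni,
Searching for a trail of evidence in a maze, \textit{Ann. Statist.} \textbf{36}
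(2008), 1726--1757.

\bibitem{bd} D. Bayer and P. Diaconis, Trailing the dovetail shuffle to its lair,
\textit{Ann. Appl. Probab.} \textbf{2} (1992), 294--313.

\bibitem{bpp} I. Benjamini, R. Pemantle and Y. Peres, Unpredictable paths and
percolation, \textit{Ann. Probab.} \textbf{26} (1998), 1198--1211.

\bibitem{bdf} A. Borodin, P. Diaconis and J. Fulman, On adding a list of numbers
(and other one-dependent determinantal processes), \textit{Bull. Amer. Math. Soc.}
\textbf{47} (2010), 639--670.

\bibitem{cd} S. Chatterjee and P. Diaconis, Speeding up Markov chains with
deterministic jumps, \textit{Probab. Theory Related Fields} \textbf{178} (2020),
1193--1214.

\bibitem{co} R. Chen and A. Ottolini, Cutoff in total variation for the shelf
shuffle, \textit{Electron. Commun. Probab.} \textbf{30} (2025), no. 44.

\bibitem{df} P. Diaconis and J. Fulman, Carries, shuffling, and symmetric
functions, \textit{Adv. in Appl. Math.} \textbf{43} (2009), 176--196.

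\bibitem{dgk} P. Diaconis, R. Graham and W. Kantor, The mathematics of perfect
shuffles, \textit{Adv. in Appl. Math.} \textbf{4} (1983), 175--196.

\bibitem{hm} O. H\"aggstr\"om and E. Mossel, Nearest-neighbor walks with low
predictability profile and percolation in $2+\epsilon$ dimensions, \textit{Ann.
Probab.} \textbf{26} (1998), 1212--1231.

\bibitem{hoe} W. Hoeffding, A class of statistics with asymptotically normal
distribution, \textit{Ann. Math. Statist.} \textbf{19} (1948), 293--325.

\bibitem{holte} J. Holte, Carries, combinatorics, and an amazing matrix,
\textit{Amer. Math. Monthly} \textbf{104} (1997), 138--149.

\bibitem{jm} J. Jonasson and B. Morris, Rapid mixing of dealer shuffles and clumpy
shuffles, \textit{Electron. Commun. Probab.} \textbf{20} (2015), no. 20.

\bibitem{lal} S. Lalley, On the rate of mixing for $p$-shuffles, \textit{Ann.
Appl. Probab.} \textbf{10} (2000), 1302--1321.

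\bibitem{mcd} C. McDiarmid, On the method of bounded differences, \textit{Surveys
in Combinatorics 1989}, Cambridge Univ. Press, 1989, 148--188.

\bibitem{thorp} OpenAI, Optimal-order mixing of the Thorp shuffle, preprint, 2026.

\bibitem{pal} M. Palomares, Comparing the mixing rates of neat riffle shuffles,
REU report, University of Michigan, 2025.

\bibitem{sel} M. Sellke, Cutoff for the asymmetric riffle shuffle, \textit{Ann.
Probab.} \textbf{50} (2022), 2244--2287.

\bibitem{ssw} M. Sellke, J. Shi and J. Wang, Universality of cutoff for riffle
shuffling, arXiv:2510.22783, 2025.

\bibitem{sta} R. Stanley, Eulerian partitions of a unit hypercube, \textit{Higher
Combinatorics} (M. Aigner, ed.), Reidel, 1977, 49.

\end{thebibliography}

\end{document}
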